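# Nearly sharp bounds for unions of fat objects via the exclusion of grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** The union of $n$ locally fat semialgebraic sets of bounded complexity in general position in $\mathbb R^d$ is shown to have $O(n^{d-1+\varepsilon})$ faces in all dimensions. The exponent $d-1$ is optimal. This is a consequence of a general dichotomy: the same bound holds for every such family of semialgebraic sets, fat or not, which contains no large grid.

## 1. Introduction

### 1.1. Statement of results

Let $d\ge 2$. A semialgebraic subset of $\mathbb R^d$ has *complexity at most $b$* if it is a Boolean combination of at most $b$ sets $\{g\ge 0\}$, where each $g$ is a polynomial of degree at most $b$. An *object* is a non-empty compact semialgebraic set. A finite family $\mathcal S$ of objects of complexity at most $b$ is in *general position* if it satisfies the following conditions:

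- **G1)** The boundary of each member carries a Whitney stratification with at most $b$ strata, each of complexity at most $b$.
- **G2)** Whenever strata of distinct members share a point, their normal spaces at that point are linearly independent.

Condition G1) can always be arranged by enlarging $b$, and G2) by generic translations.

Let $T_1,\dots,T_k$ be strata of distinct members. Remove all the other members from $T_1\cap\dots\cap T_k$. Each connected component of what remains is a *face* of the union of $\mathcal S$, and $\mathfrak c(\mathcal S)$ denotes the total number of faces.

A basic problem in combinatorial geometry is to decide which geometric hypotheses force $\mathfrak c(\mathcal S)$ to be small. If $|\mathcal S|=n$, then $\mathfrak c(\mathcal S)\lesssim n^d$, and $d$ families of thin parallel plates attain this bound. Here and below, implied constants may depend on $d$, $b$ and any parameters appearing as subscripts.

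It has long been expected that one saves almost a full power of $n$ when the objects are *fat*. The case $d=3$ is Problem 4 of the Open Problems Project [11]; see also [2, 21]. Beyond the plane, the principal results in this direction are as follows.

**Theorem 1.1** (Ezra–Sharir [13], Aronov–Efrat–Koltun–Sharir [4]). *For all $\varepsilon>0$, the bound $\mathfrak c(\mathcal S)=O(n^{d-1+\varepsilon})$ holds for fat tetrahedra when $d=3$, and for $\kappa$-round objects of bounded complexity when $d=3,4$.*

An object $a$ is $\kappa$-*round* if each of its boundary points lies in a closed ball of radius $\kappa\operatorname{diam}a$ contained in $a$. This article concerns the following much weaker hypothesis, due to de Berg [7].

- **F)** If $x\in a$ and $B$ is a closed ball centred at $x$ which does not contain $a$, then the connected component of $a\cap B$ containing $x$ has volume at least $\gamma|B|$.

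Such an object is said to be *locally $\gamma$-fat*. For instance, a convex body containing a ball of radius $\varphi\operatorname{diam}a$ is locally $\varphi^d$-fat.

**Theorem 1.2.** *Let $d\ge2$ and let $\mathcal S$ be a family of $n$ locally $\gamma$-fat objects of complexity at most $b$ in general position in $\mathbb R^d$. For all $\varepsilon>0$,*
$$\mathfrak c(\mathcal S)\lesssim_{\gamma,\varepsilon} n^{d-1+\varepsilon}.\tag{1.1}$$

The objects may be curved or non-convex, may have sharp edges, and may be of arbitrary sizes. The exponent $d-1$ cannot be lowered, even for convex polytopes: see §2.

### 1.2. Applications to moving objects and free flats

Fatness is only needed in some of the variables.

**Corollary 1.3.** *Let $2\le e\le d$ and let $\mathcal S$ be a family of $n$ objects of complexity at most $b$ in general position in $\mathbb R^{d-e}\times\mathbb R^e$. Suppose that each $a\in\mathcal S$ is the closure of its interior, and that each non-empty fibre $a_y:=\{z:(y,z)\in a\}$ is locally $\gamma$-fat in $\mathbb R^e$. Then (1.1) holds.*

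When $d=e+1$, this bounds the number of combinatorial changes in a union of algebraically moving fat objects. It also has the following consequence.

**Corollary 1.4.** *Let $1\le k\le d-2$ and $D:=(k+1)(d-k)$. Consider $n$ convex bodies $K\subset\mathbb R^d$ of complexity at most $b$, each containing a ball of radius $\varphi\operatorname{diam}K$. Suppose that the $n$ sets of $k$-flats meeting these bodies are in general position. Then $O_{\varphi,\varepsilon}(n^{D-1+\varepsilon})$ $k$-flats are tangent to $D$ of the bodies and meet no others.*

Indeed, after permuting co-ordinates, every $k$-flat has the form $\{(u,Lu+z):u\in\mathbb R^k\}$ with $|L|<C_d$. It meets $K$ if and only if $z$ lies in the image of $K$ under $(u,w)\mapsto w-Lu$, which is a fat convex body. Truncate the set of such pairs $(L,z)$ to $|L|\le C_K$, where the constants $C_K\in(C_d,2C_d)$ are generic, and apply Corollary 1.3.

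For lines avoiding balls in $\mathbb R^3$, the resulting bound $O(n^{3+\varepsilon})$ is due to Rubin [22].

### 1.3. Historical remarks

The planar problem is well understood. Near-linear bounds were obtained for fat triangles by Matoušek–Pach–Sharir–Sifrony–Welzl [20], for fat convex sets by Efrat–Sharir [12] and for locally fat sets by de Berg [7]; see also [3]. For $d=2$, the bounds of [3, 7] are sharper than (1.1).

In three dimensions, Pach–Safruti–Sharir [21] treated congruent cubes, and Theorem 1.1 followed. The argument of [13] relies on the objects being polyhedral, whilst roundness excludes sharp convex edges. In higher dimensions good bounds are available for special shapes, such as balls and axis-parallel cubes (see [2]). For general fat convex bodies, (1.1) appears to be new in every dimension $d\ge3$.

### 1.4. Unions without large grids

A *vertex* of $\mathcal S$ is a point $v$ lying on the boundaries of $d$ members. The set of these members is denoted by $I(v)$. The vertex is *free* if it belongs to no other member, and $V(\mathcal S)$ denotes the number of free vertices.

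**Definition 1.5.** A *$t$-grid* consists of disjoint subfamilies $\mathcal A_1,\dots,\mathcal A_d$, each with $t$ members, with the following property. For every $(a_1,\dots,a_d)\in\mathcal A_1\times\dots\times\mathcal A_d$, the family $\mathcal A_1\cup\dots\cup\mathcal A_d$ has a free vertex $v$ with $I(v)=\{a_1,\dots,a_d\}$.

Theorem 1.2 will be deduced from the following result, in which fatness plays no part.

**Theorem 1.6.** *Let $\mathcal S$ be a family of $n$ objects of complexity at most $b$ in general position in $\mathbb R^d$. If $\mathcal S$ contains no $t$-grid, then $\mathfrak c(\mathcal S)\lesssim_{t,\varepsilon}n^{d-1+\varepsilon}$ for all $\varepsilon>0$.*

Thus, in any class of such families which is closed under taking subfamilies, the maximal number of faces is either of order $n^d$ or at most $n^{d-1+o(1)}$. The proof is by contradiction and does not give explicit constants. A planar relative is the theorem of Fox–Pach [14] that $K_{t,t}$-free intersection graphs of curves have linearly many edges.

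### Structure of the article

- §2 contains examples, and §3 describes the ideas of the proof.
- In §4 and §5, Theorem 1.6 is reduced to the case of smooth objects and some Morse theory is recalled.
- In §6 and §7, the free vertices are covered by a small number of cells, each meeting few objects.
- Theorem 1.6 is proved in §8.
- Theorem 1.2 and Corollary 1.3 are deduced in §9.

## 2. Necessary conditions

Both examples below are intersected with $[-2,2]^d$. The vertices exhibited are transverse, and so they survive the small translations needed to achieve general position.

### 2.1. The exponent

The following construction is of a standard type (cf. [2, 4]). Take the half-space $\{x_d\le 1/(4m)\}$ together with the wedges
$$\{x_d\ge|x_j-i/m|\},\qquad 1\le j\le d-1,\quad 1\le i\le m.$$
This gives $(d-1)m+1$ uniformly fat convex polytopes. Every point with $x_d=1/(4m)$ and $x_j=i_j/m\pm 1/(4m)$ for $j<d$ is a free vertex. Hence $\mathfrak c(\mathcal S)\gtrsim n^{d-1}$.

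### 2.2. The fatness hypothesis

The connected component in F) cannot be replaced by the whole of $a\cap B$. Indeed, the sets
$$\{x_j\le0\}\cup\{2\cdot4^{-i}\le x_j\le3\cdot 4^{-i}\},\qquad 1\le j\le d,\quad 1\le i\le m,$$
satisfy this weaker condition uniformly, yet they form an $m$-grid.

## 3. Key features of the analysis

Suppose that grid-free families can have about $n^\alpha$ free vertices, where $\alpha>d-1$ is as large as possible. The proof rests on three observations.

1) **Localisation.** The free vertices can essentially be covered by $r^\alpha$ cells, each meeting $n/r$ objects. For $d=3$, output-sensitive cuttings of this kind are due to Agarwal–Ezra–Sharir [1], who use vertical decompositions. Here a weaker substitute is constructed in all dimensions. It combines the sampling method of Clarkson–Shor [10] with the single-cell charging scheme of Halperin–Sharir [17], Sharir [23] and Basu [5]. As in Chazelle's hierarchical cuttings [9], vertices are counted inside the cells of the preceding generation.

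2) **Codimension two.** A typical object contributes free vertices to $r^{\alpha-1}$ cells, whereas the intersection of two boundaries enters only $O(r^{d-2})$ cells. Similar objects therefore behave like parallel plates in most of the relevant cells, and this produces a grid. Counting the cells entered by a variety is the mechanism behind polynomial partitioning (see [16]), and a count of this kind is applied to edges of tetrahedra in [13].

3) **Scale.** A ball in which no two boundaries cross can contain uncovered pieces of only boundedly many large fat objects. A dimension count then excludes large grids of fat objects.

## 4. Reductions

Standard facts from real algebraic geometry [6, 8] are used freely. In particular, a set defined from sets of bounded complexity by a first-order formula of bounded length has bounded complexity. It has $O(1)$ connected components, each of which is path-connected and of bounded complexity.

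### 4.1. From faces to vertices

**Lemma 4.1.** *If $\mathcal S$ is in general position, then $\mathfrak c(\mathcal S)\lesssim V(\mathcal S)+n^{d-1}$.*

*Proof.* Transverse intersections of Whitney stratifications are Whitney, so the closure of a face is a union of faces [15]. Fix a linear function with finitely many, and hence $O(1)$, critical points on each intersection of strata.

Assign to each face a point $x$ of its closure at which this function is least. Then $x$ is a critical point on the intersection of the $k\le d$ strata containing it. If $k=d$, then $x$ is a free vertex. Otherwise it is one of $O(n^{d-1})$ points. At most $d$ members meet a small neighbourhood of $x$, so $x$ is assigned to $O(1)$ faces. ∎

### 4.2. Smoothing

**Definition 4.2.** A finite family of objects is *regular* if each member has the form $a=\{f_a\le0\}$ with $f_a$ smooth and, at every point, the gradients of those $f_a$ which vanish there are linearly independent.

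A *corner* of an arbitrary family of objects is a point $v$ belonging to exactly $d$ members $a_1,\dots,a_d$ such that, in suitable smooth co-ordinates $y$ centred at $v$, each $a_i$ agrees locally with $\{y_i\le0\}$ or with $\{y_i=0\}$. By G1) and G2), every free vertex of a family in general position is a corner.

**Lemma 4.3.** *Let $\mathcal S$ be any finite family of objects of complexity at most $b$, let $P$ be a finite set of corners and let $\omega>0$. There is a regular family $(\tilde a)_{a\in\mathcal S}$ of complexity $O(1)$ with the following properties.*

1. *The interior of $\tilde a$ contains $a$, and $\tilde a$ lies in the $\omega$-neighbourhood of $a$.*
2. *The new family has distinct free vertices $\tilde v$, for $v\in P$, with $I(\tilde v)=\{\tilde a:v\in a\}$.*

*Proof.* By the finiteness theorem for closed semialgebraic sets [8], one may write $a=\{f\le0\}$, where
$$f(x)=\max\{|x|^2-C_a,\ \min_i\max_j g_{ij}(x)\}$$
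involves $O(1)$ polynomials of degree $O(1)$. Replace each maximum or minimum of two terms $u,w$ by $\frac12\big(u+w\pm\sqrt{(u-w)^2+h^2}\big)$. This gives a smooth function $f^h$ with $|f^h-f|\le Ch$, whose graph has bounded complexity.

Put $\tilde a:=\{f^h\le\lambda_a\}$, where $2Ch<\lambda_a<3Ch$. Then (1) holds for small $h$. By Sard's theorem, the family is regular for almost every choice of the $\lambda_a$.

At each $v\in P$ take a small cube $[0,u]^d$ in the co-ordinates $y$. These cubes can be chosen disjoint from each other and from the members not containing $v$. If $h$ is small, the defining function of $\tilde a_i$ is negative on the face $y_i=0$ and positive on the face $y_i=u$, and no other new member meets the cube. The Poincaré–Miranda theorem gives a common zero $\tilde v$. ∎

**Lemma 4.4.** *To prove Theorem 1.6, it suffices to show, for every $b$, that $V(\mathcal S)\lesssim_{t,\varepsilon}n^{d-1+\varepsilon}$ for regular families of complexity at most $b$ with no $t$-grid.*

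*Proof.* Given $\mathcal S$ as in Theorem 1.6, apply Lemma 4.3 to the set of all its free vertices. By Lemma 4.1, it remains to check that the new family has no $t$-grid when $\omega$ is small.

Otherwise, some fixed subfamilies $\mathcal A_1,\dots,\mathcal A_d$ give a grid along a sequence $\omega\to0$. For $(a_1,\dots,a_d)\in\prod_j\mathcal A_j$, the corresponding vertices lie within $\omega$ of each $a_j$ and outside every member of $\bigcup_j\mathcal A_j$. A limit point lies in every $a_j$ and in the interior of no member of $\bigcup_j\mathcal A_j$. By G2) it is a free vertex of that family. Thus $\mathcal S$ contains a $t$-grid, a contradiction. ∎

## 5. Basic geometric preliminaries

Throughout §§5–8, $\mathcal S$ is a regular family of $n$ objects of complexity at most $b$.

For $I\subseteq\mathcal S$, the set $Z_I:=\bigcap_{a\in I}\partial a$ is empty or a smooth manifold of dimension $d-|I|$, with $Z_\emptyset:=\mathbb R^d$. If $|I|=d$, then $Z_I$ has at most $s=O(1)$ points. If $|I|=d-1$, then $Z_I$ is compact and is called a *curve*.

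For $\mathcal R\subseteq\mathcal S$ define
$$X(\mathcal R):=\{x: f_a(x)\ge0\text{ for all }a\in\mathcal R\}.$$
The connected components of this closed set are the *cells* of $\mathcal R$. Let $V(\mathcal R,\Omega)$ denote the number of vertices of $\mathcal R$ lying in a set $\Omega$.

Fix $\tau(x):=|x-c|^2$. For generic $c$, each restriction $\tau|_{Z_I}$ with $|I|<d$ is a Morse function, and none of its critical points lies on the boundary of a member outside $I$ (see [15]). The critical points arising from sets $I\subseteq\mathcal R$ with $|I|<d$ are called the *critical points of $\mathcal R$*. In particular, at a vertex, $\tau$ has non-zero derivative along each of the $d$ curves through it.

**Lemma 5.1.** *Let $\mathcal R\subseteq\mathcal S$ and $r\ge1$ satisfy $|\mathcal R|\le 2r$.*

1. *The family $\mathcal R$ has $O(r^{d-1})$ critical points.*
2. *If $I\subseteq\mathcal S$ and $|I|\le d$, then every component of $Z_I\cap X(\mathcal R)$ contains a vertex or a critical point of $\mathcal R\cup I$. There are $O(r^{d-|I|})$ such components.*
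3. *If a cell $\sigma$ of $\mathcal R$ contains $q$ critical points of $\mathcal R$, then at most $q+1$ vertices of $\mathcal R$ are local minima of $\tau|_\sigma$.*

*Proof.* Each $\tau|_{Z_I}$ has $O(1)$ critical points, which gives (1).

For (2), let $x$ minimise $\tau$ on the component and put $I':=I\cup\{a\in\mathcal R:x\in\partial a\}$. Near $x$, the manifold $Z_{I'}$ lies in the component. Hence $x$ is a vertex or a critical point of $\tau|_{Z_{I'}}$. There are $O(r^{d-|I|})$ choices of $I'$.

For (3), apply Morse theory for manifolds with corners [15] to the sets $\sigma\cap\{\tau\le u\}$. Passing a vertex creates a new component if the vertex is a local minimum, and otherwise preserves the homotopy type. Passing a critical point attaches at most one cell, up to homotopy, and so reduces the number of components by at most one. For large $u$ the set is connected. ∎

## 6. Counting vertices in many cells

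### 6.1. A relative single-cell estimate

**Definition 6.1.** Let $\kappa\ge1$. A subfamily $\mathcal R'\subseteq\mathcal R$ is a *$\kappa$-net* if the following holds for every curve $Z_J$ with $J\subseteq\mathcal R$. Each arc of $Z_J$ containing at least $\kappa$ vertices of $\mathcal R$ meets the boundary of a member of $\mathcal R'\setminus J$.

Fix such a net, suppose that $|\mathcal R|\le2r$ with $r\ge1$, and let $\Omega$ be a union of cells of $\mathcal R'$. Let $N_i$ be the number of vertices $v\in\Omega$ of $\mathcal R$, free or not, with $|I(v)\setminus\mathcal R'|=i$.

**Lemma 6.2.** *For $0\le i\le d$ one has $N_i\lesssim\kappa^i\big(V(\mathcal R',\Omega)+r^{d-1}\big)$.*

*Proof.* The case $i=0$ is trivial. Let $v$ be counted by $N_i$ with $i\ge1$. Choose $a\in I(v)\setminus\mathcal R'$ and put $J:=I(v)\setminus\{a\}$. Follow $Z_J$ from $v$ in the direction of increasing $\tau$, until reaching a critical point or the boundary of a member of $\mathcal R'\setminus J$.

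This path stays in $X(\mathcal R')$ and hence in $\Omega$. It ends at a critical point or at a vertex counted by $N_{i-1}$. By the net property, at most $2d\kappa$ vertices lead to any one endpoint. Thus $N_i\lesssim\kappa(N_{i-1}+r^{d-1})$, and the result follows by induction. ∎

If attention is restricted to a small number of cells of $\mathcal R$, then almost a full factor of $\kappa$ is gained.

**Proposition 6.3.** *If $\Omega^*\subseteq\Omega$ is a union of $F$ cells of $\mathcal R$, then for all $0<\eta<1$,*
$$V(\mathcal R,\Omega^*)\lesssim_\eta\kappa^{d-1+\eta}M,\qquad\text{where }M:=V(\mathcal R',\Omega)+F+r^{d-1}.$$

### 6.2. The charging argument

The following proof adapts the scheme of [5, 17, 23], with the members of $\mathcal R'$ held fixed.

*Proof (of Proposition 6.3).* For $\mathcal R'\subseteq\mathcal T\subseteq\mathcal R$, call a cell of $\mathcal T$ *marked* if it meets $\Omega^*$. There are at most $F$ marked cells, and they lie in $\Omega$. A vertex of $\mathcal T$ is *marked* if it lies in a marked cell. Call a vertex $v$ *new* if $I(v)\cap\mathcal R'=\emptyset$. The *index* of $v$ is the number of points of $Z_{I(v)}$ at which $\tau$ exceeds $\tau(v)$. It is less than $s$ and does not depend on $\mathcal T$.

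Form $\mathcal R(p)$ by adjoining each member of $\mathcal R\setminus\mathcal R'$ to $\mathcal R'$ independently with probability $p$. Let $U_j(p)$ be the expected number of new marked vertices of $\mathcal R(p)$ of index less than $j$, so that $U_0=0$. Suppose $p\kappa\ge1$. By Lemma 6.2,
$$U_j(p)\lesssim(p\kappa)^dM\qquad\text{and}\qquad\sum_{i<d}p^iN_i\lesssim(p\kappa)^{d-1}M.\tag{6.1}$$
The sum is the expected number of vertices of $\mathcal R(p)$ in $\Omega$ which are not new.

**Claim.** *There is a constant $C\ge1$ such that, for $1\le j\le s$, all integers $k\ge2$ and $\kappa^{-1}\le p\le1$,*
$$U_j(p)\le C\big((p\kappa)^{d-1}M+k^{d-1}U_s(p/k)+k^dU_{j-1}(p/k)\big).\tag{6.2}$$

Assume this for the moment. Put $\lambda_s:=1$. For $j=s,\dots,1$ in turn, choose $k_j\ge2$ with $Ck_j^{-\eta}\le\lambda_j/3$ and put $\lambda_{j-1}:=\lambda_j/(3Ck_j)$. For a large constant $A$, consider the bounds
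$$U_j(p)\le A\lambda_j(p\kappa)^{d-1+\eta}M,\qquad 0\le j\le s.\tag{6.3}$$
For $1\le p\kappa\le\max_jk_j$ they follow from (6.1). For larger $p$ they follow by induction on $\lceil\log_2(p\kappa)\rceil$. Indeed, with $k=k_j$, each of the three terms in (6.2) is at most one third of the right-hand side of (6.3). Since $V(\mathcal R,\Omega^*)\le U_s(1)+\sum_{i<d}N_i$, the proposition follows.

It remains to prove the claim. Write $\mathcal T:=\mathcal R(p)$. Call a new vertex $u$ of $\mathcal T$ *shallow* if it becomes marked after deleting at most $k$ members of $\mathcal T\setminus(\mathcal R'\cup I(u))$.

Retain each member of $\mathcal T\setminus\mathcal R'$ with probability $1/k$. The resulting family is distributed as $\mathcal R(p/k)$. Deleting members only enlarges cells, so a shallow vertex is a marked vertex of this family with probability at least $k^{-d}(1-1/k)^k\ge k^{-d}/4$. Therefore
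$$\mathbf E\,\#\{\text{shallow vertices of index less than }j\}\le4k^dU_j(p/k).\tag{6.4}$$

By Lemma 5.1, only $O(M)$ marked vertices are local minima of $\tau$ on their cells. Let $v$ be any other new marked vertex of index less than $j$. Near $v$ the cell is an orthant, and $\tau$ decreases along one of its edges. This edge lies on a curve $Z_J$ with $J=I(v)\setminus\{a\}$.

Walk along $Z_J$ from $v$ in the opposite direction. Then $\tau$ increases and the walk enters the interior of $a$. Stop at the first occurrence of one of the following events, giving priority to those listed earlier:

- (a) a critical point is reached;
- (b) the boundary of a member of $\mathcal R'$ is reached;
- (c) another marked vertex is reached;
- (d) the boundaries of $k$ distinct members of $\mathcal T\setminus I(v)$ have been met.

The walk stays in $\Omega$. Because of (c), two walks never share an arc, so each point is reached by at most $2d$ walks.

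*Events (a) and (b).* The walk ends at a critical point or at a vertex in $\Omega$ which is not new. By Lemma 5.1 and (6.1), the expected number of such walks is $O((p\kappa)^{d-1}M)$.

*Event (c).* The endpoint $w$ is not interior to $a$, so the walk returns to $\partial a$. Let $v'$ be the last point at which it does so; possibly $v'=w$. Then $I(v')=I(v)$, and $v'$ has smaller index than $v$.

Delete the members outside $I(v)$ whose boundaries were met. There are at most $k$ of these, and none belongs to $\mathcal R'$. The arc from $v'$ to $w$ now lies in a single cell, which is marked because it contains $w$. Hence $v'$ is shallow. By (6.4), these walks contribute $O(k^dU_{j-1}(p/k))$.

*Event (d).* Let $a_1,\dots,a_k$ be the members met, in order, and let $u_i$ be the first point of the walk on $\partial a_i$. After deleting $a,a_1,\dots,a_{i-1}$, the arc from $v$ to $u_i$ lies in a marked cell. The walk thus contains $k$ shallow vertices. By (6.4), these walks contribute $O(k^{d-1}U_s(p/k))$.

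Summing the contributions gives (6.2). ∎

## 7. Covering the free vertices

### 7.1. A stopping time construction

For $1\le r<n$, let $\bar V(r)$ be the expectation of $V(\mathcal R)$, where $\mathcal R$ contains each member of $\mathcal S$ independently with probability $r/n$. Put
$$Q:=1+r^{1-d}\,\bar V(r).$$

**Proposition 7.1.** *Let $0<\varepsilon<1$, let $r$ be sufficiently large in terms of $d,b,\varepsilon$, and let $n>r$. There exist numbers $r=r_0<\dots<r_L=n$, with $r_j\ge2r_{j-1}$ for $1\le j<L$, and collections of sets $\mathcal C_1,\dots,\mathcal C_L$ with the following properties.*

1. *Every free vertex of $\mathcal S$ lies in a set belonging to some $\mathcal C_j$.*
2. *One has $|\mathcal C_j|\le Qr_j^{d-1+\varepsilon}$.*
3. *Each $\sigma\in\mathcal C_j$ meets at most $nr_j^{\varepsilon-1}$ members of $\mathcal S$.*
4. *For $j<L$, the sets in $\mathcal C_j$ are cells of a subfamily $\mathcal R_j$ with $|\mathcal R_j|\le2r_j$.*

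*Proof.* Put $\eta:=\varepsilon/(4d)$ and $r_j:=\min\{n,r_{j-1}^{1+\eta}\}$, stopping when $n$ is reached. Define
$$k_j:=r_j/r_{j-1},\qquad\kappa_j:=k_j(\log r_j)^2,\qquad m_j:=\kappa_j^d.$$
Then $k_j\le r_j^\eta$ and $\kappa_j\le r_j^{2\eta}$.

*Choosing the samples.* Give the members of $\mathcal S$ independent uniform labels in $[0,1]$, and let $\mathcal R_j$ consist of those with label at most $r_j/n$. The $\mathcal R_j$ are nested and $\mathcal R_L=\mathcal S$. Each of the following properties fails with probability $O(1/r_j)$:

- (i) $|\mathcal R_j|\le2r_j$;
- (ii) for $j\ge1$, the family $\mathcal R_{j-1}$ is a $\kappa_j$-net in $\mathcal R_j$;
- (iii) for $j\ge1$, every cell of $\mathcal R_j$ which meets at most $m_j$ members of $\mathcal R_j$ meets at most $m_j(n/r_j)(\log r_j)^2$ other members of $\mathcal S$.

For (i), apply Chebyshev's inequality.

For (ii), condition on a family $\mathcal R_j$ satisfying (i). Its curves carry $O(r_j^d)$ runs of $\lceil\kappa_j\rceil$ consecutive vertices. A run on $Z_J$ involves at least $\kappa_j/s$ members outside $J$. Each of these lies in $\mathcal R_{j-1}$ independently with probability $1/k_j$. Thus all are missed with probability at most $\exp(-(\log r_j)^2/s)$.

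For (iii), note that a cell of $\mathcal R_j$ is also a cell of the subfamily $\mathcal T\subseteq\mathcal R_j$ of members which meet it. Any $\mathcal T\subseteq\mathcal S$ with $|\mathcal T|\le m_j$ has $O(m_j^d)$ cells. For one of these to violate (iii), all of $\mathcal T$ must be selected and every other member meeting it must be rejected. The failure probability is therefore at most a constant multiple of
$$\sum_{0\le i\le m_j}\binom ni\Big(\frac{r_j}n\Big)^i m_j^d\exp\big(-m_j(\log r_j)^2\big)\lesssim r_j^{-1}.$$

By Markov's inequality, $V(\mathcal R_0)\le2\bar V(r)$ with probability at least $1/2$. Since $\sum_jr_j^{-1}\lesssim r^{-1}$, one may fix an outcome for which all of these properties hold.

*Constructing the cover.* Let $\Omega_0:=X(\mathcal R_0)$. Given $\Omega_{j-1}$, consider the cells of $\mathcal R_j$ which it contains. Those meeting at most $m_j$ members of $\mathcal R_j$ form $\mathcal C_j$. The union of the others is $\Omega_j$. Finally, add to $\mathcal C_L$ the singletons $\{v\}$, where $v$ ranges over the vertices of $\mathcal S$ in $\Omega_L$.

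Properties (1) and (4) are immediate. Property (3) follows from (iii), together with the fact that each added singleton meets exactly $d$ members.

*Counting the cells.* Let $F_j$ be the number of cells in $\Omega_j$ and put $V_j:=V(\mathcal R_j,\Omega_j)$. If $a\in\mathcal R_j$ meets a cell $\sigma$ of $\mathcal R_j$, then $\partial a\cap\sigma$ contains a vertex or a critical point of $\mathcal R_j$, by Lemma 5.1(2). Each such point lies on at most $d$ boundaries. Hence
$$m_jF_j\lesssim V_j+r_j^{d-1}.$$
Proposition 6.3 now gives
$$V_j\lesssim_\eta\kappa_j^{d-1+\eta}\big(V_{j-1}+r_j^{d-1}\big)+\kappa_j^{\eta-1}V_j.$$
Since $\kappa_j\ge(\log r)^2$ is large, the last term can be absorbed on the left. Thus
$$V_j\le k_j^{d-1+\eta}(\log r_j)^{2d}\big(V_{j-1}+r_j^{d-1}\big).$$
Iterating, and using $V_0\le2Qr^{d-1}$ and $j\lesssim_\eta\log\log r_j$, one obtains
$$V_j\le(\log r_j)^{2dj}\,r_j^{d-1+\eta}\Big(2Q+\sum_{i=1}^jk_i^{d-1}\Big)\le Qr_j^{d-1+(d+1)\eta}.$$

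The sets in $\mathcal C_j$ are disjoint, and each contains a vertex or a critical point of $\mathcal R_j$ lying in $\Omega_{j-1}$. By Lemma 6.2,
$$|\mathcal C_j|\lesssim\kappa_j^d\big(V_{j-1}+r_j^{d-1}\big)\lesssim Qr_j^{d-1+(3d+1)\eta}.$$
As $(3d+1)\eta<\varepsilon$ and $r$ is large, (2) follows. ∎

### 7.2. Spread measures

**Definition 7.2.** Let $d-1<\beta\le d$. A probability measure $\mu$ on the free vertices of $\mathcal S$ is *$(\beta,\Lambda)$-spread* if
$$\mu\{v:I(v)\subseteq\mathcal A\}\le\Lambda(|\mathcal A|/n)^\beta\qquad\text{for all }\mathcal A\subseteq\mathcal S.$$

If $v\in\sigma$, then every member of $I(v)$ meets $\sigma$. For such a measure, Proposition 7.1 therefore implies
$$\mu\Big(\bigcup_{\sigma\in\mathcal C_j}\sigma\Big)\le\Lambda Q\,r_j^{d-1-\beta+(d+1)\varepsilon}.\tag{7.1}$$

**Corollary 7.3.** *If $\mathcal S$ admits a $(\beta,\Lambda)$-spread measure, then $Z_I\ne\emptyset$ for at least $cn^d$ of the $d$-element sets $I\subseteq\mathcal S$. Here $c>0$ depends only on $d,b,\beta$ and $\Lambda$.*

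*Proof.* Put $\delta:=\beta-d+1$ and $\varepsilon:=\delta/(2d+2)$. Let $r$ be a large constant depending on $d,b,\beta,\Lambda$. If $n\le r$, the result is trivial, since there is at least one vertex.

Otherwise, summing (7.1) in $j$ gives $1\lesssim_\delta\Lambda Qr^{-\delta/2}$. For large $r$ this forces $Q\ge2$, and so $\bar V(r)\ge1$. On the other hand,
$$\bar V(r)\le s(r/n)^d\,\#\{I:|I|=d,\ Z_I\neq\emptyset\}.$$
Combining these two bounds completes the proof. ∎

## 8. Proof of the grid theorem

### 8.1. An extremal family

Fix $d,b,t$; implied constants may now also depend on $t$. Let $f(N)$ be the maximum of $V(\mathcal S)$ over regular families of at most $N$ objects of complexity at most $b$ with no $t$-grid. Put
$$\alpha:=\limsup_{N\to\infty}\frac{\log f(N)}{\log N}\le d.$$
By Lemma 4.4, it suffices to show that $\alpha\le d-1$. Suppose otherwise, and fix $\varepsilon>0$ so small that
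$$\beta:=\alpha-\varepsilon,\quad\delta:=\beta-d+1\qquad\text{satisfy}\qquad 0<\delta<1,\quad(2d+5)\varepsilon<\delta^2.$$

Among the above families with at most $N$ members, choose a non-empty one which maximises $V(\mathcal S)/|\mathcal S|^\beta$. This maximum tends to infinity with $N$. Hence $n:=|\mathcal S|$ can be taken arbitrarily large, with $V(\mathcal S)\ge n^\beta$.

Let $\mu$ be the uniform probability measure on the free vertices of $\mathcal S$. A free vertex with $I(v)\subseteq\mathcal A$ is also a free vertex of $\mathcal A$. By maximality, $\mu$ is therefore $(\beta,1)$-spread.

The remaining parameters are chosen in the following order. First $r$ is taken large, then $\theta>0$ is taken small in terms of $r$, and finally $n$ is taken large in terms of both.

### 8.2. Selecting a scale

Apply Proposition 7.1. By the definition of $\alpha$, one has $\bar V(r)\lesssim_\varepsilon r^{\alpha+\varepsilon}$, and so $Q\le r^{\delta+3\varepsilon}$. By (7.1), the collections $\mathcal C_j$ with $r_j>r^2$ carry total mass
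$$O_\varepsilon\big(r^{-\delta+(2d+5)\varepsilon}\big)\le1/2.$$
These include $\mathcal C_L$. At most $\log_2r$ collections remain, so one of them carries mass at least $1/(2\log_2r)$.

Thus there exist $\rho\in[r,r^2]$, a subfamily $\mathcal R$ with $|\mathcal R|\le2\rho$ and a collection $\mathcal C$ of cells of $\mathcal R$ such that
$$|\mathcal C|\le\rho^{\beta+4\varepsilon},\qquad\mu\Big(\bigcup_{\sigma\in\mathcal C}\sigma\Big)\ge\rho^{-\varepsilon}.\tag{8.1}$$
Moreover, each $\sigma\in\mathcal C$ meets at most $\ell:=n\rho^{\varepsilon-1}$ members of $\mathcal S$.

### 8.3. Sorting the objects

For $a\in\mathcal S$ and $\sigma\in\mathcal C$, let $\Sigma(a,\sigma)$ be the union of those components of $\partial a\cap\sigma$ which contain a free vertex of $\mathcal S$. This is a compact set of complexity $O_r(1)$. Say that $(a_1,\dots,a_d)$ is *$\sigma$-incident* if
$$\Sigma(a_1,\sigma)\cap\dots\cap\Sigma(a_d,\sigma)\ne\emptyset,$$
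and define
$$E(a):=\{(\sigma,a_2,\dots,a_d)\in\mathcal C\times\mathcal S^{d-1}:(a,a_2,\dots,a_d)\text{ is }\sigma\text{-incident}\}.$$

For each of the $O_r(1)$ cells $\sigma$, incidence is a semialgebraic relation of complexity $O_r(1)$ between the parameters describing the sets $\Sigma(a_i,\sigma)$. By the standard bound on sign patterns [6], the set system $\{E(a)\}$ has VC-dimension $O_r(1)$.

Haussler's packing lemma [18] states that, in a system of VC-dimension $h$ on $N$ points, any collection of sets with pairwise symmetric differences at least $\lambda N$ has $O_h(\lambda^{-h})$ elements. Consequently, $\mathcal S\setminus\mathcal R$ splits into $O_{r,\theta}(1)$ classes, within each of which
$$|E(a)\,\triangle\,E(a')|\le\theta n^{d-1}.\tag{8.2}$$
Divide each class into *groups* of exactly $t$ members, leaving fewer than $t$ over. Only $O_{r,\theta}(1)$ members of $\mathcal S$, including those of $\mathcal R$, belong to no group.

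A product $G_1\times\dots\times G_d$ of groups is *$\sigma$-uniform* if either all or none of its elements are $\sigma$-incident.

**Lemma 8.1.** *For each $\sigma\in\mathcal C$, at most $dt^{d+1}\theta n^d$ tuples lie in products which are not $\sigma$-uniform.*

*Proof.* Such a product contains two tuples which differ in a single entry and of which exactly one is $\sigma$-incident. This pair of tuples determines the product. There are $d$ choices for the position and at most $nt$ choices for the two differing entries. By (8.2), there are then at most $\theta n^{d-1}$ choices for the other entries. Each product has $t^d$ elements. ∎

### 8.4. Discarding the tangled groups

A group is *tangled in $\sigma$* if it has distinct members $a,a'$ with $\partial a\cap\partial a'\cap\sigma\ne\emptyset$. A free vertex $v\in\sigma\in\mathcal C$ of $\mathcal S$ is *good* if each member of $I(v)$ belongs to a group which is not tangled in $\sigma$.

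**Lemma 8.2.** *The good vertices have total mass at least $\rho^{-\varepsilon}/2$.*

*Proof.* Let $\mathcal B_\sigma$ consist of the members which meet $\sigma$ and whose group is tangled in $\sigma$. Put $q_\sigma:=|\mathcal B_\sigma|\le\ell$. By Lemma 5.1(2) with $|I|=2$, each group is tangled in $O(\rho^{d-2})$ cells. Hence
$$\sum_{\sigma\in\mathcal C}q_\sigma\lesssim n\rho^{d-2}.$$

Suppose $q_\sigma\ge1$. Cover the members meeting $\sigma$ by at most $2\ell/q_\sigma$ sets, each of size at most $q_\sigma$. If $v\in\sigma$ and $I(v)$ meets $\mathcal B_\sigma$, then $I(v)$ lies in the union of $\mathcal B_\sigma$ with $d-1$ of these sets. Since $\mu$ is $(\beta,1)$-spread, the mass of such vertices is at most
$$(2\ell/q_\sigma)^{d-1}(dq_\sigma/n)^\beta\lesssim(\ell/n)^{d-1}(q_\sigma/n)^\delta.$$
By Hölder's inequality and (8.1), the sum over $\sigma$ is at most a constant multiple of
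$$\rho^{(\varepsilon-1)(d-1)}\,\rho^{(\beta+4\varepsilon)(1-\delta)}\,\rho^{(d-2)\delta}\le\rho^{-\delta^2+(d+3)\varepsilon},$$
where the identity $\beta=d-1+\delta$ has been used. By the choice of $\varepsilon$, this mass is at most $\rho^{-\varepsilon}/4$ for large $r$.

Finally, $O_{r,\theta}(n^{d-1})$ vertices involve a member which belongs to no group. As $V(\mathcal S)\ge n^\beta$, their mass is at most $\rho^{-\varepsilon}/4$ for large $n$. The lemma now follows from (8.1). ∎

### 8.5. Constructing the grid

*Proof (of Theorem 1.6).* By Lemma 8.2 and (8.1), there is a cell $\sigma\in\mathcal C$ whose set $P$ of good vertices satisfies $\mu(P)\ge\Lambda^{-1}$, where $\Lambda:=r^{2d+2}$. Put $\mathcal S':=\bigcup_{v\in P}I(v)$. For all $\mathcal A\subseteq\mathcal S'$,
$$\frac{\#\{v\in P:I(v)\subseteq\mathcal A\}}{|P|}\le\Lambda\Big(\frac{|\mathcal A|}n\Big)^\beta\le\Lambda\Big(\frac{|\mathcal A|}{|\mathcal S'|}\Big)^\beta.\tag{8.3}$$
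Taking $\mathcal A=\mathcal S'$ shows that $|\mathcal S'|\ge\Lambda^{-1/\beta}n$.

A vertex $v\in P$ lies in no member of $\mathcal R$, so it is interior to $\sigma$. Near $v$, the set $\Sigma(a,\sigma)$ therefore agrees with $\partial a$ when $a\in I(v)$ and is empty otherwise. Thus $P$ is a set of corners of the family $(\Sigma(a,\sigma))_{a\in\mathcal S'}$.

Apply Lemma 4.3 to this family, taking $\omega$ so small that $d$ of the new sets meet only if the corresponding old sets do. The result is a regular family of complexity $O_r(1)$. By (8.3), it admits a $(\beta,\Lambda)$-spread measure. Corollary 7.3 then shows that at least $c_rn^d$ tuples of members of $\mathcal S'$ are $\sigma$-incident. Crucially, $c_r>0$ does not depend on $\theta$ or $n$.

Take $\theta:=c_r/(2dt^{d+1})$. Only $O(n^{d-1})$ tuples have two entries in the same group. By Lemma 8.1, some $\sigma$-incident tuple from $\mathcal S'$ therefore lies in a $\sigma$-uniform product of distinct groups $G_1,\dots,G_d$. Each of these groups meets $\mathcal S'$, so none of them is tangled in $\sigma$.

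Let $(a_1,\dots,a_d)\in G_1\times\dots\times G_d$. By uniformity, there is a point $x\in\bigcap_j\Sigma(a_j,\sigma)$. Fix $j$ and $a'\in G_j\setminus\{a_j\}$, and let $K$ be the component of $\partial a_j\cap\sigma$ containing $x$. Since $G_j$ is not tangled in $\sigma$, the set $K$ misses $\partial a'$. It also contains a free vertex of $\mathcal S$, which cannot be interior to $a'$. As $K$ is connected, it follows that $K\cap a'=\emptyset$.

Hence $x$ is a free vertex of $G_1\cup\dots\cup G_d$ with $I(x)=\{a_1,\dots,a_d\}$. The groups thus form a $t$-grid in $\mathcal S$, which is a contradiction. ∎

## 9. Going from grids to fat objects

### 9.1. Fat objects in a single ball

For an open ball $B$, let $\frac12B$ denote the concentric open ball of half the radius.

**Lemma 9.1.** *There is an integer $m=m(d,b,\gamma)$ such that no open ball $B$ and locally $\gamma$-fat objects $a_1,\dots,a_m$ of complexity at most $b$ satisfy all of the following:*

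1. *no $a_i$ is contained in $B$;*
2. *$\partial a_i\cap\partial a_j\cap B=\emptyset$ for $i\ne j$;*
3. *each $a_i$ contains a point $x_i\in\frac12B$ which lies in no other $a_j$.*

*Proof.* Suppose otherwise. By (1) and F), the component of $a_i\cap B$ containing $x_i$ has volume at least $\gamma2^{-d}|B|$. Some point $z$ therefore lies in at least $\gamma2^{-d}m$ of these components. Restrict attention to the corresponding indices.

Number the $O(1)$ components of each set $B\setminus a_i$. Colour a pair $i<j$ by two numbers: that of the component of $B\setminus a_i$ containing $x_j$, and that of the component of $B\setminus a_j$ containing $x_i$. For large $m$, Ramsey's theorem gives a monochromatic triple, say $1<2<3$. There are then four paths in $B$:

- from $z$ to $x_1$, inside $a_1$;
- from $x_1$ to $x_2$, avoiding $a_3$;
- from $x_2$ to $x_3$, avoiding $a_1$;
- from $x_3$ to $z$, inside $a_3$.

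Regard these as the sides of a square. Since $B$ is convex, they extend to a continuous map of the square into $B$.

The continuous function $g_i:=\operatorname{dist}(\cdot,a_i)-\operatorname{dist}(\cdot,\mathbb R^d\setminus a_i)$ vanishes precisely on $\partial a_i$. Now $g_1\le0$ on the first side and $g_1>0$ on the third, whilst $g_3>0$ on the second and $g_3\le0$ on the fourth. The Poincaré–Miranda theorem gives a common zero in $B$, contradicting (2). ∎

### 9.2. Indiscernible arrays

A grid may involve many different length scales. It is convenient to handle these by working in a sufficiently saturated real closed field $\mathbf R$.

A sequence of tuples is *indiscernible over* a set $A$ if all its increasing finite subsequences of a given length satisfy the same first-order formulas with parameters in $A$. Several sequences are *mutually indiscernible over $A$* if each is indiscernible over $A$ together with all the others.

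**Theorem 9.2** (Kaplan–Onshuus–Usvyatsov [19]). *Suppose that $k$ infinite sequences are mutually indiscernible over $A\subset\mathbf R$, and that $y$ lies in an $A$-definable set of dimension at most $h$. Then at least $k-h$ of the sequences are mutually indiscernible over $A$ together with $y$.*

Indeed, $y$ is definable from $A$ and at most $h$ of its co-ordinates. Real closed fields are dp-minimal [24], so [19, Lemma 4.1] applies to these co-ordinates one at a time.

The sets of complexity at most $b$ form a single semialgebraic family, and will be identified with their parameters.

**Proposition 9.3.** *Let $d\ge2$ and $m\ge1$. There do not exist $d$ mutually indiscernible sequences $\mathcal I_j=(a_{j,i})_{i\in\mathbb Q}$ of non-empty, closed and bounded semialgebraic subsets of $\mathbf R^d$ with the following properties:*

- **P1)** *$\dim(\partial a_{j,i}\cap\partial a_{j,i'})\le d-2$ for all $j$ and all $i\neq i'$.*
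- **P2)** *No $m$ distinct terms of one sequence satisfy conditions (1)–(3) of Lemma 9.1 for any open ball in $\mathbf R^d$.*
- **P3)** *There is a point $x\in\mathbf R^d$ such that, for all $j$, one has $x\in a_{j,i}$ if and only if $i=0$.*

*Proof.* Suppose that such sequences exist. For $i<i'$, let $Y_j(i,i')$ consist of $\partial a_{j,i}\cap\partial a_{j,i'}$ together with the lexicographically least point of $a_{j,i'}$. This is a non-empty, closed and bounded subset of $a_{j,i'}$ of dimension at most $d-2$. In particular, distances to it are attained. Write $\mathcal I_j':=(a_{j,i})_{|i|<2}$.

**Claim.** *There is no open ball $B$ and index $j$ such that $x\in\frac12B$, the ball $B$ misses $Y_j(0,1)$, and $\mathcal I'_j$ is indiscernible over the centre and radius of $B$.*

Indeed, by indiscernibility, such a ball would miss $Y_j(i,i')$ for all $-2<i<i'<2$. Any $m$ terms of $\mathcal I_j'$ would then satisfy conditions (1) and (2) of Lemma 9.1. For $1\le l\le m$, consider an increasing $m$-tuple of indices whose $l$th entry is $0$. By P3), its $l$th set contains a point of $\frac12B$ which lies in none of the others. By indiscernibility, the same holds for every increasing $m$-tuple. Thus condition (3) also holds, contradicting P2). This proves the claim.

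Now put
$$\rho:=\min_j\operatorname{dist}\big(x,Y_j(0,1)\big),\qquad Y':=\bigcup_j\big(Y_j(-3,-2)\cup Y_j(2,3)\big).$$
Note that $\rho>0$ by P3). There are two cases.

*The near case: $\operatorname{dist}(x,Y')\le4\rho$.* Choose $y\in Y'$ with $|x-y|\le4\rho$. The $d$ sequences $\mathcal I_j'$ are mutually indiscernible over the set $A$ of terms with $|i|\ge2$. The pair $(y,\rho)$ lies in the $A$-definable set $Y'\times\mathbf R$, which has dimension at most $d-1$. By Theorem 9.2, some $\mathcal I_j'$ is indiscernible over $(y,\rho)$.

Since $|x-y|/\rho\le4$, there is a vector $q\in\mathbb Q^d$ with $|x-y-\rho q|<\rho/4$. The ball $B(y+\rho q,\rho/2)$ lies in $B(x,\rho)$, and so it misses $Y_j(0,1)$. This contradicts the claim.

*The far case: $\operatorname{dist}(x,Y')>4\rho$.* After relabelling, there is a point $y\in Y_1(0,1)$ with $|x-y|=\rho$. The $d-1$ sequences $\mathcal I_2,\dots,\mathcal I_d$ are mutually indiscernible over $\mathcal I_1$, and $\dim Y_1(0,1)\le d-2$. By Theorem 9.2, some $\mathcal I_j$ with $j\ge2$ is indiscernible over $y$.

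Write $u(i,i'):=\operatorname{dist}(y,Y_j(i,i'))$. By indiscernibility, the three numbers $u(-3,-2)$, $u(0,1)$, $u(2,3)$ form a monotone sequence. Therefore
$$u(0,1)\ge u_*:=\min\{u(-3,-2),u(2,3)\}>3\rho.$$
The ball $B:=B(y,u_*)$ thus misses $Y_j(0,1)$, and $x\in\frac12B$. Its centre and radius are definable from $y$, $a_{j,\pm2}$ and $a_{j,\pm3}$, over which $\mathcal I_j'$ is indiscernible. Once again, this contradicts the claim. ∎

### 9.3. Conclusion of the argument

*Proof (of Theorem 1.2).* By Theorem 1.6, it suffices to show that, for some $t=t(d,b,\gamma)$, no family satisfying the hypotheses contains a $t$-grid. Suppose instead that such grids exist for every $t$.

By Ramsey's theorem and compactness (see [24, Chapter 4]), there are mutually indiscernible sequences $(a_{j,i})_{i\in\mathbb Q}$, $1\le j\le d$, in $\mathbf R$ with the following property. They satisfy every first-order condition which holds for all choices of distinct members from the classes $\mathcal A_1,\dots,\mathcal A_d$ of these grids.

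In particular, the sets are non-empty, closed and bounded. Dimension is definable in semialgebraic families, so P1) follows from G2). Property P2) follows from Lemma 9.1, whose conclusion is a first-order statement about $m$ sets. Finally, Definition 1.5 shows that any finitely many of the conditions in P3) can be satisfied simultaneously. By saturation, P3) holds. This contradicts Proposition 9.3. ∎

*Proof (of Corollary 1.3).* Again suppose that $t$-grids exist for every $t$. Each member is the closure of its interior. Near a grid vertex there is therefore a non-empty open set of points lying in the $d$ corresponding members and in no other member of the grid.

For distinct members $a,a'$ one has $\partial(a_y)\subseteq(\partial a)_y$ and $\dim(\partial a\cap\partial a')\le d-2$. Hence
$$\dim\big(\partial(a_y)\cap\partial(a'_y)\big)\le e-2\tag{9.1}$$
for all $y$ outside a nowhere dense set. The above open set thus contains a point $(y,z)$ for which (9.1) holds for all pairs of distinct members of the grid.

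Pass to $\mathbf R$ as before. This yields $d$ mutually indiscernible sequences and a point $(y,z)$ which lies in $a_{j,i}$ precisely when $i=0$, such that (9.1) holds for all pairs of distinct terms. By Theorem 9.2, some $e$ of the sequences remain mutually indiscernible over $y$.

The fibres over $y$ of the terms of these sequences are non-empty, by indiscernibility. They satisfy P1) by (9.1), P2) by Lemma 9.1 in dimension $e$, and P3) with the point $z$. This contradicts Proposition 9.3 in dimension $e$, and Theorem 1.6 completes the proof. ∎
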